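# The Grothendieck rings of the twisted, quantum and modular Heisenberg categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cautis–Sussan conjecture that the twisted Heisenberg category categorifies the twisted Heisenberg algebra. We also prove the Brundan–Savage–Webster conjecture on the Grothendieck ring of the quantum Heisenberg category. Beyond these conjectures, we determine the Grothendieck rings of the degenerate and quantum Heisenberg categories in positive characteristic and at roots of unity. The main step is that the affine and finite Hecke algebras of $GL_n$ have the same $K_0$ over every field, even when their global dimension is infinite.

## 1. Introduction

A Heisenberg category is a monoidal category of planar diagrams generated by two dual objects $\uparrow,\downarrow$. The basic question is whether its Grothendieck ring is the Heisenberg algebra it was designed to categorify. We write $K_0(\mathcal C)$ for the split Grothendieck group of the additive Karoubi envelope of $\mathcal C$.

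### Previous results

Khovanov [Kh] posed this question for his original category. Brundan, Savage and Webster answered it for the degenerate categories of every central charge in characteristic zero [BSW1]. They extended the answer to positively graded symmetric Frobenius superalgebras whose degree zero part is purely even and semisimple [BSW3]. The following cases are not covered, and to my knowledge have remained open.

* **The twisted category** $\mathcal H_{tw}$ of Cautis and Sussan [CS]. The twisted Heisenberg algebra embeds in its Grothendieck algebra, and equality is conjectured. Its trace was computed by Oğuz and Reeks [OR], and its center by Kvinge, Oğuz and Reeks [KOR].
* **The quantum categories.** The answer is conjectured in [BSW2, §1] for $q$ not a root of unity. The obstruction identified there, and again in [BSW4], is that $K_0$ of the affine Hecke algebra was not known.
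* **Positive characteristic and roots of unity.** It is noted in [BSW5] that the characteristic zero answer cannot hold in characteristic $p$.

### New results

Let $\Gamma=\mathbb Q[p_1,p_3,\dots]$. Give it the form $\langle Q_\lambda,Q_\mu\rangle=2^{\ell(\lambda)}\delta_{\lambda\mu}$ on Schur $Q$-functions, and let $f^\perp$ be the adjoint of multiplication by $f$. The twisted Heisenberg algebra $\mathfrak h_{tw}\subset\operatorname{End}\Gamma$ is generated by $p_r,p_r^\perp$ for odd $r$, with $[p_r^\perp,p_s]=\frac r2\delta_{rs}$. In $K_0(\mathcal H_{tw})$ we use even morphisms and identify each class with its parity shift.

**Theorem A.** *Over $\mathbb C$, the Fock space action identifies $K_0(\mathcal H_{tw})$ with the subring of $\mathfrak h_{tw}$ having $\mathbb Z$-basis*
$$2^{-\lfloor(\ell(\lambda)+\ell(\mu))/2\rfloor}\,Q_\lambda Q_\mu^\perp\qquad(\lambda,\mu\text{ strict partitions}).$$
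*In particular $\mathbb Q\otimes K_0(\mathcal H_{tw})\cong\mathfrak h_{tw}$, which proves the Cautis–Sussan conjecture.*

Now let $k$ be any field. We treat two cases together.

* **(D)** $q=1$, $\sigma(x)=x+1$, $O=k[x]$. Here $e=\operatorname{char}k$, or $e=\infty$ in characteristic zero.
* **(Q)** $q\in k^\times\setminus\{1\}$, $\sigma(x)=qx$, $O=k[x^{\pm1}]$. Here $e\le\infty$ is the order of $q$.

For $\kappa\in\mathbb Z$, let $\mathcal Heis_\kappa$ be the Heisenberg category of central charge $\kappa$. In case (D) this is the degenerate category [Br]. In case (Q) it is the quantum category $\mathcal Heis_\kappa(z,t)$ of [BSW2], with $v,t\in k^\times$, $z=v-v^{-1}$ and $q=v^2$.

Let $\mathrm{Sym}$ be the ring of symmetric functions over $\mathbb Z$, and put $\mathrm{Sym}^{(e)}=\mathrm{Sym}\cap\mathbb Q[p_r:e\nmid r]$. Consider the $\mathbb Q$-algebra generated by two commuting families $(p_r^+)$ and $(p_r^-)$, with cross relations
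$$[p_r^+,p_s^-]=\kappa r\,\delta_{rs}.\tag{1}$$
Let $\mathfrak h_\kappa^{(e)}$ be its subring generated by the elements $f^\pm$ for $f\in\mathrm{Sym}^{(e)}$.

**Theorem B.** *In both cases, for every field and every $\kappa$, there is a ring isomorphism $K_0(\mathcal Heis_\kappa)\cong\mathfrak h_\kappa^{(e)}$.*

Case (D) with $e=\infty$ is the theorem of [BSW1]. Case (Q) with $e=\infty$ is the conjecture of [BSW2].

Let $H_n\subset A_n$ be the finite and affine Hecke algebras. In case (D), $H_n=kS_n$ and $A_n$ is the degenerate affine Hecke algebra.

**Theorem C.** *Induction gives $K_0(H_n)\cong K_0(A_n)$. More generally, if $Z$ is a polynomial algebra over $k$ in any set of variables, then*
$$K_0(H_m)\otimes K_0(H_n)\cong K_0(A_m\otimes A_n\otimes Z).$$

For $n\ge e$ the algebra $A_n$ has infinite global dimension, so the regularity argument of [BSW1] is unavailable. Instead we embed $A_n$ in an affine Schur category and filter that category in two ways. The first filtration uses a version of Lusztig's quantum Frobenius. Its layers lift to subalgebras, which shows that $K_0(A_n)$ injects into $K_0$ of the Schur category. The second filtration, by highest weights, computes the latter group. It is a weak form of the affine cell structures of Koenig–Xi, Cui and Nakajima (see [Na]), and we prove what we need directly.

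The reduction from Heisenberg categories to affine algebras follows [Kh, BSW1]. The proof of Theorem A is independent of §§3–6 and uses the main theorem of [KOR]. The twisted category in positive characteristic is not treated.

## 2. Chains and layers

A *chain* in a $k$-linear category $\mathcal C$ is a sequence of objects $U_1,U_2,\dots$ such that every object is a summand of a finite direct sum of them. Let $\mathcal C_i$ be the category of summands of finite sums of $U_1,\dots,U_i$. The $i$th *layer* $B_i$ is the quotient of $\operatorname{End}(U_i)$ by the morphisms factoring through $\mathcal C_{i-1}$. Forming layers commutes with tensoring by a $k$-algebra.

**Lemma 1.**

(a) *The sequence $K_0(\mathcal C_{i-1})\to K_0(\mathcal C_i)\to K_0(B_i)$ is exact.*

(b) *If $\operatorname{End}(U_i)\to B_i$ has an algebra section, this is a split short exact sequence.*

(c) *For a finite chain, the simple $\mathcal C$-modules correspond bijectively to the simple modules of all the layers. The bijection preserves central characters.*

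Part (b) is a variant of [BSW1, Theorem 2.2].

*Proof.* Put $U=U_i$ and $\mathcal D=\mathcal C_{i-1}$.

(a) Suppose $[X]-[Y]$ maps to zero. After adding copies of $U$ to both objects, there is $f:X\to Y$ with an inverse $g$ modulo $\mathcal D$. Write $1-gf=\beta\alpha$, where $\alpha:X\to W$ and $W\in\mathcal D$. Then $(f,\alpha):X\to Y\oplus W$ is a split monomorphism. Its complement $W'$ vanishes modulo $\mathcal D$, so it lies in $\mathcal D$. Hence $[X]-[Y]=[W]-[W']$.

(b) The section splits the second map. Suppose $X,Y\in\mathcal D$ have equal classes in $K_0(\mathcal C_i)$. After adding an object of $\mathcal D$ to both, we have an isomorphism $\theta:X\oplus U^a\to Y\oplus U^a$. Its corner $U^a\to U^a$ is invertible modulo $\mathcal D$. Composing with an automorphism supplied by the section, we may assume that this corner is $1-\beta\alpha$, where $\alpha:U^a\to W$ and $W\in\mathcal D$.

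One row operation and one column operation on $\theta\oplus1_W$ change the corner to $1$. Its Schur complement is then an isomorphism $X\oplus W\cong Y\oplus W$.

(c) For an idempotent $\varepsilon$ in an algebra $\Lambda$, the simple $\Lambda$-modules correspond to those of $\varepsilon\Lambda\varepsilon$ together with those of $\Lambda/\Lambda\varepsilon\Lambda$. Iterate this. ∎

## 3. The affine Schur category

Put $P=O^{\otimes n}$, with variables $x_1,\dots,x_n$, and set
$$\zeta(u,u')=\frac{\sigma u-u'}{u-u'}.$$
The generators $T_i$ of $H_n$ satisfy the braid relations and $(T_i-q)(T_i+1)=0$. Multiplication identifies both $P\otimes H_n$ and $H_n\otimes P$ with $A_n$, and
$$T_ig-s_i(g)T_i=(q-\zeta(x_i,x_{i+1}))(g-s_ig)\qquad(g\in P).$$
Symmetric polynomials are central, and $A_n\cong A_n^{op}$ by a map fixing the generators. There is a retraction $\mathrm{ev}:A_n\to H_n$, sending $x_1$ to $0$ in case (D) and to $1$ in case (Q).

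For a composition $\lambda$ of $n$, let $S_\lambda,H_\lambda,A_\lambda=PH_\lambda$ be the parabolic subgroup and subalgebras. Put
$$P_\lambda=P^{S_\lambda},\qquad M_\lambda=A_n\Big/\sum_{s_i\in S_\lambda}A_n(T_i-q).$$
For a module $N$, let $N^\lambda$ be the subspace on which $T_i=q$ for all $s_i\in S_\lambda$. The module $M_{(n)}$ is $P$, with action
$$T_ih=qh+\zeta(x_i,x_{i+1})(s_ih-h).\tag{2}$$
Thus $P^\lambda=P_\lambda$.

The *affine Schur category* $\mathcal S_n$ has the compositions of $n$ as objects. A morphism $\mu\to\lambda$ is an element of $(M_\mu)^\lambda$, and morphisms compose by multiplying representatives in $A_n$. We will use the following facts.

* $\operatorname{End}(1^n)=A_n$.
* A morphism $\mu\to\lambda$ induces a map $P_\mu\to P_\lambda$.
* Concatenation gives functors $\mathcal S_a\otimes\mathcal S_b\to\mathcal S_{a+b}$.
* Rearranged compositions are isomorphic, via $T_d$ for a block permutation $d$.
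* Every $g\in P_\lambda$ is an endomorphism of $\lambda$.

If $S_\nu\subset S_\lambda$, there are morphisms $1:\lambda\to\nu$ and $\mathrm{Tr}=\sum T_w:\nu\to\lambda$. The sum is over the minimal representatives of $S_\lambda/S_\nu$.

Minimal representatives $d$ of $S_\lambda\backslash S_n/S_\mu$ correspond to nonnegative integer matrices with row sums $\lambda$ and column sums $\mu$. Let $\nu(d)$ list the nonzero entries row by row. Then $S_{\nu(d)}=S_\lambda\cap dS_\mu d^{-1}$, and $T_d$ is a morphism $\mu\to\nu(d)$.

**Lemma 2.** *Every morphism $\mu\to\lambda$ is uniquely of the form $\sum_d\mathrm{Tr}\circ g_d\circ T_d$ with $g_d\in P_{\nu(d)}$.*

*Proof.* We have $A_n=A_\lambda\otimes_{H_\lambda}H_n$. By the Mackey decomposition for $H_n$,
$$M_\mu=\bigoplus_dA_\lambda\otimes_{H_{\nu(d)}}kT_d=\bigoplus_dH_\lambda\otimes_{H_{\nu(d)}}PT_d,$$
where $H_{\nu(d)}$ acts on $PT_d$ by (2).

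For any $H_\nu$-module $N$, an element $\sum T_w\otimes n_w$ of $H_\lambda\otimes_{H_\nu}N$ is $\lambda$-invariant exactly when all $n_w$ equal a single element of $N^\nu$. This follows by multiplying by each $T_i$ and comparing coefficients. Now use $P^\nu=P_\nu$. ∎

So morphism spaces are finite over the central algebra $P_{(n)}$. The same definitions and proof work over the generic ground ring $\mathfrak o$, which is $\mathbb Z$ in case (D) and $\mathbb Z[q^{\pm1}]$ in case (Q). Hence $\mathcal S_n$ is obtained from its $\mathfrak o$-form by base change.

We next represent morphisms by matrices. Let $K$ be a field containing the ground ring, and let $D\subset K$ consist of $n$ distinct elements, nonzero in case (Q). Let $X_\lambda(D)$ be the set of ordered set partitions $\xi=(\xi_1,\xi_2,\dots)$ of $D$ with $|\xi_i|=\lambda_i$. Each $h\in P_\lambda$ has a value $h(\xi)$.

**Lemma 3.** *Each $\varphi:\mu\to\lambda$ has a unique matrix over $K$ such that*
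$$(\varphi h)(\xi)=\sum_{\eta\in X_\mu(D)}\varphi(\xi,\eta)h(\eta)\qquad(h\in P_\mu,\ \xi\in X_\lambda(D)).$$
*Composition is matrix multiplication. Moreover:*

(a) *Suppose $\varphi(\xi,\eta)\ne0$ and $u,\sigma u\in D$. If the block of $u$ is no later than the block of $\sigma u$ in $\xi$, the same holds in $\eta$.*

(b) *For $\mathrm{Tr}:\nu\to\lambda$, the entry $\mathrm{Tr}(\xi,\eta)$ vanishes unless $\xi$ is obtained by merging consecutive blocks of $\eta$. In that case it equals $\prod\zeta(u,u')$, over the pairs in one block of $\xi$ with $u$ in a later block of $\eta$ than $u'$.*

*Proof.* For an ordering $y$ of $D$, write $yw=(y_{w(1)},\dots,y_{w(n)})$. Iterating (2) gives
$$(T_wh)(y)=\Big(\prod\zeta(u,u')\Big)h(yw)+\sum_{w'<w}c_{w'}h(yw').\tag{3}$$
Here $<$ is the Bruhat order, and the product is over the pairs with $u$ before $u'$ in $y$ and after $u'$ in $yw$. This proves existence. The evaluations $P_\mu\to K$ are distinct ring homomorphisms, hence linearly independent, which gives uniqueness.

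For (a), list $\xi$ by an ordering in which $u$ precedes $\sigma u$. Since $\zeta(u,\sigma u)=0$, no application of (2) can reverse this pair.

For (b), the support statement is clear. Let $w$ be the longest representative occurring in $\mathrm{Tr}$, and list $\xi$ by an ordering $y$ such that $yw$ lists $\eta$. Only the leading term of $T_w$ in (3) contributes $h(\eta)$, and it has the stated coefficient. ∎

Taking $D$ generic in (3) also shows that $A_n$ acts faithfully on $P$.

## 4. The Frobenius quotient

For a composition $\lambda$, put $f_i(t)=\prod(t-x_j)$ and $f_i^\sigma(t)=\prod(t-\sigma x_j)$, where $j$ runs over the $i$th block. Let $J_\lambda\subset P_\lambda$ be the ideal generated by the coefficients of all the $f_i^\sigma-f_i$.

If $e<\infty$, put $\pi(t)=t^e-t$ in case (D) and $\pi(t)=t^e$ in case (Q). For a composition $\mu$ of $m$, let $\bar P_\mu=(O^{\otimes m})^{S_\mu}$, in new variables $w_1,\dots,w_m$. Denote its block polynomials by $\bar f_i$. If $e=\infty$, only $m=0$ is allowed below, with $em=0$.

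**Lemma 4.**

(a) *Each element of $J_\lambda$ is a sum of endomorphisms factoring through compositions obtained by replacing a part $\lambda_i$ by $(1,\lambda_i-1)$.*

(b) *We have $J_\lambda=P_\lambda$ unless $\lambda=e\mu$ for some $\mu$. In that case $f_i(t)\mapsto\bar f_i(\pi(t))$ defines an isomorphism $P_{e\mu}/J_{e\mu}\cong\bar P_\mu$, written $g\mapsto\bar g$.*

*Proof.* It suffices to treat one block, of size $a$. By Lemma 3(b) and Lagrange interpolation,
$$\mathrm{Tr}\Big((x_1-\sigma x_1)\prod_{j>1}(t-x_j)\Big)=\sum_if^\sigma(x_i)\prod_{j\ne i}\frac{t-x_j}{x_i-x_j}=f^\sigma(t)-f(t),$$
where $\mathrm{Tr}:(1,a-1)\to(a)$. An endomorphism of $(a)$ is determined by its value on $1\in P$, so (a) follows.

The equations $f^\sigma=f$ are affine-linear in the coefficients of $f$. In case (D) they say $f(t-1)=f(t)$. In case (Q) they say that $q^j-1$ annihilates the coefficient of $t^{a-j}$, and the constant term is a unit. In both cases they say exactly that $e\mid a$ and $f$ is a polynomial in $\pi(t)$. This proves (b). ∎

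Let $\mathcal G_m$ be the *undeformed* affine Schur category. Its objects are the compositions of $m$. A morphism $\mu\to\lambda$ is an $S_m$-equivariant function
$$X_\lambda(\{1,\dots,m\})\times X_\mu(\{1,\dots,m\})\longrightarrow O^{\otimes m},$$
and morphisms compose as matrices. The $S_m$-orbits of pairs $(\xi,\eta)$ are indexed by the matrices $(|\xi_i\cap\eta_j|)$. The morphisms supported on one orbit form a copy of $\bar P_\nu$, where $\nu$ lists the nonzero entries. In particular, $\bar P_\mu$ is the algebra of diagonal endomorphisms of $\mu$.

Let $\mathcal S_n^{(r)}$ be the quotient of $\mathcal S_n$ by the ideal generated by the objects having more than $r$ parts equal to $1$.

**Proposition 5.** *The object $(1^r,\lambda)$ vanishes in $\mathcal S_n^{(r)}$ unless $\lambda=e\mu$. If $n=r+em$, the full subcategory on the objects $(1^r,e\mu)$ is isomorphic to $A_r\otimes\mathcal G_m$. The isomorphism sends $a\otimes g\in A_r\otimes P_{e\mu}$ to $a\otimes\bar g$.*

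*Proof.* The first assertion follows from Lemma 4.

Let $K=k(\beta_1,\dots,\beta_r,\alpha_1,\dots,\alpha_m)$ be a rational function field, and put $w_j=\pi(\alpha_j)$. Let $D$ consist of the $\beta_i$ and the $\sigma$-orbits $\Omega_j$ of the $\alpha_j$. Call an ordered partition of $D$ *closed* if each $\Omega_j$ lies within one block.

Suppose $\xi$ is closed and $\varphi(\xi,\eta)\ne0$. By Lemma 3(a), block numbers in $\eta$ weakly increase around each cycle $\Omega_j$, so $\eta$ is closed. Hence restricting matrices to closed partitions is a functor $F$. A closed partition has at most $r$ singleton blocks, so $F$ factors through $\mathcal S_n^{(r)}$.

*The case $r=0$.* Closed partitions of type $e\lambda$ are the same as elements of $X_\lambda(\{1,\dots,m\})$. We compute $F(\mathrm{Tr}\circ g\circ T_d)$. It vanishes unless $e$ divides every part of $\nu(d)$, so assume this. Since $\sigma$ permutes each orbit,
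$$\prod_{u\in\Omega_i,\ u'\in\Omega_j}\zeta(u,u')=1\qquad(i\ne j).\tag{4}$$
So each merging entry of $\mathrm{Tr}$ in Lemma 3(b) equals $1$ on closed partitions. The element $g$ acts diagonally, by $\bar g$.

The permutation $d$ permutes the $m$ consecutive intervals of length $e$, preserving the order within each. Thus $T_d$ is a product of elements $T_\tau$, where $\tau$ swaps two adjacent intervals. Each $T_\tau$ is an endomorphism of the object $(e,\dots,e)$. For closed $\xi$, the entry $T_\tau(\xi,\eta)$ can be nonzero only if $\eta=\xi$ or $\eta$ is $\xi$ with the two orbits swapped. The second entry is $1$, by (3) and (4). The two entries add up to $T_\tau\cdot1=q^{e^2}=1$, so the first is $0$. Therefore $F(T_d)$ simply permutes the orbits.

It follows that $F(\mathrm{Tr}\circ g\circ T_d)$ is the morphism of $\mathcal G_m$ given by $\bar g$ on the $S_m$-orbit whose matrix is that of $d$ divided by $e$. By Lemmas 2 and 4(b), $F$ maps onto $\mathcal G_m$ with kernel $\bigoplus_d\mathrm{Tr}\circ J_{\nu(d)}\circ T_d$. This kernel vanishes in $\mathcal S_{em}^{(0)}$ by Lemma 4(a). This proves the case $r=0$.

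*The general case.* By the case $r=0$, concatenation induces a functor $A_r\otimes\mathcal G_m\to\mathcal S_n^{(r)}$.

To see that it is full, take a matrix with row sums $(1^r,e\lambda)$ and column sums $(1^r,e\mu)$. Its first $r$ rows contain $r$ ones, and so do its first $r$ columns. If these are not the same entries, the corresponding morphisms of Lemma 2 factor through an object with more than $r$ ones. Otherwise the matrix is block diagonal, and those morphisms come from $A_r\otimes\mathcal S_{em}$.

To see that it is faithful, apply $F$. This sends $a\otimes c$ to the Kronecker product of the matrix of $a$ over $k(\beta)$ with the matrix $c$. That map is injective, because $A_r$ acts faithfully on polynomials and $k(\beta)\otimes_kk(\alpha)$ embeds in $K$. ∎

From now on, order partitions lexicographically. For a partition $\mu$, take variables $a_1,\dots,a_{\mu_1}$ indexed by its columns. Let $E_\mu\subset O^{\otimes\mu_1}$ be the invariants under permutations of columns of equal length. The assignment
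$$\bar f_i(t)\longmapsto\prod_{c\le\mu_i}(t-a_c)\tag{5}$$
identifies $E_\mu$ with the quotient of $\bar P_\mu$ by the relations $\bar f_{i+1}\mid\bar f_i$. Thus $E_\mu$ is the polynomial algebra on the nonleading coefficients of the quotients $\bar f_i/\bar f_{i+1}$, with their constant terms inverted in case (Q).

**Lemma 6.** *For the chain in $\mathcal G_m$ consisting of the partitions in decreasing order, the layer at $\mu$ is $E_\mu$. The diagonal algebra $\bar P_\mu$ maps onto it by (5).*

*Proof.* Assume $m>0$, and call the layer $B$. Allow zero parts, which does not change isomorphism classes of objects. Then the morphism spaces are $1_\lambda G1_\mu$, where $G=(\mathrm{Mat}_m(O)^{\otimes m})^{S_m}$ and the $1_\lambda$ are its weight idempotents.

For a commutative $k$-algebra $R$ and $g\in\mathrm{Mat}_m(O\otimes R)$, let $\Phi(g)\in B\otimes R$ be the class of $1_\mu g^{\otimes m}1_\mu$, with tensor power taken over $R$. If $U$ is upper unitriangular, then $U^{\otimes m}1_\mu-1_\mu$ factors through weights greater than $\mu$. The same holds for $1_\mu L^{\otimes m}-1_\mu$ if $L$ is lower unitriangular. Hence
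$$\Phi(LhU)=\Phi(h).\tag{6}$$

*The map $\bar P_\mu\to B$ is onto.* Choose a basis of $\mathrm{Mat}_m(O)$ containing $1$, and take finitely many of its elements $b_0=1,b_1,\dots,b_s$. Let $g=1+\sum t_jb_j$ over $R=k[t_0,\dots,t_s]/(t_0,\dots,t_s)^{m+1}$. The coefficients of $g^{\otimes m}$ have the same span as those of $(\sum t_jb_j)^{\otimes m}$, by translation in $t_0$. The latter are orbit sums of basis tensors, and they span $G$ as the finite set varies. Since $g\equiv1$ modulo a nilpotent ideal, $g=LhU$ with $h$ diagonal. By (6), $\Phi(g)$ lies in the image of $\bar P_\mu\otimes R$.

*The divisibility relations hold in $B$.* Take $R=k[t]/(t^N)$ and $u=1-tw\in O\otimes R$. Let $g$ be the identity except for the following block in positions $i,i+1$:
$$\begin{pmatrix}u&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\u^{-1}&1\end{pmatrix}\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}\begin{pmatrix}1&-u^{-1}\\0&1\end{pmatrix}.$$
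By (6), $\Phi(g)=F_i(t)/F_{i+1}(t)$, where $F_i(t)=t^{\mu_i}\bar f_i(1/t)$. On the other hand, the lower right entry of the block is zero. So every nonzero entry of $1_\mu g^{\otimes m}1_\mu$ contains exactly $\mu_i-\mu_{i+1}$ factors $u$. Since $N$ is arbitrary, $F_i/F_{i+1}\in B[[t]]$ is a polynomial of degree at most $\mu_i-\mu_{i+1}$. This means $\bar f_{i+1}\mid\bar f_i$, so $B$ is a quotient of $E_\mu$.

*There are no further relations.* Give the $a_c$ arbitrary values in $\bar k$, nonzero in case (Q). Let $\mu'$ be the conjugate partition. Make $G$ act on $(\bar k^m)^{\otimes m}$ by evaluating the $c$th group of $\mu'_c$ variables at $a_c$. This action commutes with $S_{\mu'}$, so it preserves the image $\bigotimes_c\Lambda^{\mu_c'}(\bar k^m)$ of the antisymmetrizer.

All weights of this module, once sorted, are dominated by $\mu$. Its $\mu$-weight space is a line on which $\bar P_\mu$ acts by (5). Thus every homomorphism $E_\mu\to\bar k$ factors through $B$, and so $B=E_\mu$. ∎

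## 5. Proof of Theorem C

### The first chain

**Proposition 7.** *For every $k$-algebra $R$, the map $K_0(A_n\otimes R)\to K_0(\mathcal S_n\otimes R)$ is injective.*

*Proof.* List the objects $(1^r,e\mu)$ with $\mu$ a partition, first by decreasing $r$ and then by decreasing $\mu$. By Proposition 5 and downward induction on $r$, every composition with at least $r$ ones is a summand of a sum of listed objects with at least $r$ ones. So the list is a chain, and it starts with $(1^n)$. By Proposition 5 and Lemma 6, its layers are
$$A_r\otimes E_\mu\qquad(r+e|\mu|=n).\tag{7}$$

The surjection $P_{e\mu}\to E_\mu$ has an algebra section, obtained by lifting the polynomial generators. In case (Q), the inverted generators lift to the units $f_i(0)/f_{i+1}(0)$. The composite
$$A_r\otimes E_\mu\longrightarrow A_r\otimes P_{e\mu}\longrightarrow\operatorname{End}(1^r,e\mu)$$
is therefore a section of the map to the layer. Tensor with $R$ and apply Lemma 1(b) at each step. ∎

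### The second chain

We need the classification of simple $A_r$-modules. Over an algebraically closed field, a *segment* is a sequence $[a,j]=(a,\sigma^{-1}a,\dots,\sigma^{1-j}a)$, with $a\ne0$ in case (Q). A *multisegment* is a finite multiset of segments, and its *support* is the multiset of all their entries. If $e<\infty$, a *period* is a multisegment $\{[\sigma^ia,j]:i\in\mathbb Z/e\}$. A multisegment is *aperiodic* if it contains no period.

> **Known classification.** Over an algebraically closed field, the number of simple $A_r$-modules with a given central character equals the number of aperiodic multisegments with that support.

See [AM, Theorem B] for case (Q) and [Kl, Part I] for case (D). Equivalently, on each $\sigma$-orbit this number is a weight multiplicity of $U(\mathfrak n^+)$ of type $A_{e-1}^{(1)}$ or $A_\infty$. In that form both cases also follow from [KL, BK, Ro].

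**Proposition 8.** *Take the chain in $\mathcal S_n$ consisting of the partitions in decreasing order. Its layer $B_\lambda$ surjects onto $E_\lambda$ with nilpotent kernel.*

*Proof.* First work over $\mathfrak o$, where $\sigma$ has infinite order. Let $K=\operatorname{Frac}(\mathfrak o)(a_1,\dots,a_{\lambda_1})$, and define
$$\eta_i=\{\sigma^{1-i}a_c:c\le\lambda_i\},\qquad D=\bigcup_i\eta_i.$$

Suppose $\varphi:\lambda\to\nu$ has $\varphi(\xi,\eta)\ne0$. By Lemma 3(a), each string $a_c,\sigma^{-1}a_c,\dots$ occupies strictly increasing blocks of $\xi$. Any $j$ blocks of $\xi$ therefore contain at most $\sum_c\min(j,\lambda_c')=\lambda_1+\dots+\lambda_j$ elements. So $\nu$, once sorted, is dominated by $\lambda$. If $\nu=\lambda$, equality for the first $j$ blocks, for every $j$, forces $\xi=\eta$.

Consequently $\chi(\varphi)=\varphi(\eta,\eta)$ is a ring homomorphism $B_\lambda\to K$. By uniqueness in Lemma 3, its values are invariant under permutations of columns of equal length. They are also integral over $\chi(P_{(n)})$. The rings $\mathfrak o[a_c]$ and $\mathfrak o[a_c^{\pm1}]$ are integrally closed, so $\chi$ takes values in the $\mathfrak o$-form of $E_\lambda$.

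We have $\chi(f_i)=\prod_{c\le\lambda_i}(t-\sigma^{1-i}a_c)$. Since $\sigma$ is an invertible affine map, the image of $\chi$ contains the coefficients of all the polynomials $\prod_{c\le\lambda_i}(t-a_c)$ and of their successive quotients. In case (Q) it also contains the inverses of their constant terms. So $\chi$ is onto. Base change gives a surjection $B_\lambda\to E_\lambda$ over $k$.

To prove nilpotence we may assume that $k$ is algebraically closed. Fix a central character $\gamma$. We count the simple $\mathcal S_n$-modules with this character using Lemma 1(c) for both chains.

In the first chain, a point of $E_\mu$ is a multiset of pairs $(w,j)$, one for each column, where $j$ is the column length. Such a pair contributes $j$ copies of the orbit $\pi^{-1}(w)$ to the central character. Identify it with the period of length $j$ segments on that orbit, which has the same support. Every multisegment is uniquely the union of an aperiodic multisegment and some periods. By (7) and the classification, the number of simple modules with character $\gamma$ is therefore the number of *all* multisegments with support $\gamma$. This number is finite.

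In the second chain, a point of $E_\lambda$ is a multisegment $\{[a_c,\lambda_c']\}$. Through $\chi$ it gives a simple $B_\lambda$-module whose central character is its support. These modules are distinct, so by the count they exhaust the simple modules of the layers.

Hence $\ker\chi$ lies in the Jacobson radical of $B_\lambda$. That radical is nilpotent, because $B_\lambda$ is finite over a finitely generated central $k$-algebra. ∎

### Conclusion

Call a $k$-algebra $R$ *stable* if $K_0(R)\to K_0(R\otimes E)$ is bijective for every algebra $E=k[t_1,\dots,t_a,s_1^{\pm1},\dots,s_b^{\pm1}]$.

Let $R$ be stable. Nilpotent ideals do not affect $K_0$, so Proposition 8 shows that the unit map gives $K_0(R)\cong K_0(B_\lambda\otimes R)$. By Lemma 1(a), $K_0(\mathcal S_n\otimes R)$ is generated by the images of $K_0(R)$ under the unit maps $R\to\operatorname{End}(\lambda)\otimes R$.

The composite $A_n\xrightarrow{\mathrm{ev}}H_n\subset A_n$ fixes $H_n$, so it induces an endofunctor of $\mathcal S_n$ fixing every object. This functor fixes the generators just found. It is therefore the identity on $K_0(\mathcal S_n\otimes R)$, and by Proposition 7 also on $K_0(A_n\otimes R)$. Since $\mathrm{ev}$ is a retraction,
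$$K_0(A_n\otimes R)\cong K_0(H_n\otimes R)\cong K_0(H_n)\otimes K_0(R).\tag{8}$$
The second isomorphism holds because $H_n$ modulo its radical is a product of matrix algebras over $k$ [Ma].

Each $R\otimes E$ is also stable, so (8) shows that $A_n\otimes R$ is stable. A polynomial algebra $Z$ is stable by Grothendieck's theorem on regular rings, together with the fact that $K_0$ commutes with filtered colimits. Applying (8) twice proves Theorem C. ∎

## 6. Proof of Theorem B

We use the following results of [Br] in case (D) and [BSW2] in case (Q). They hold over any field.

**(H1)** The category is pivotal, and dots and crossings give homomorphisms $A_n\to\operatorname{End}(\uparrow^n)$. For $\kappa\le0$ we have $\downarrow\uparrow\;\cong\;\uparrow\downarrow\oplus\,\mathbb 1^{\oplus(-\kappa)}$.

**(H2)** There is a monoidal isomorphism $\mathcal Heis_\kappa\cong\mathcal Heis_{-\kappa}^{op}$, with $t$ inverted in case (Q). It exchanges $\uparrow$ and $\downarrow$ and twists the finite Hecke algebras by the sign automorphism.

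**(H3)** (Basis theorem.) The algebra $Z=\operatorname{End}(\mathbb 1)$ is a polynomial algebra. Morphism spaces are free over $Z$, which acts at the right edge. A basis consists of one reduced diagram for each matching of endpoints, with an arbitrary monomial of $O$ on each strand. Changing the reduced diagrams or the positions of the dots is unitriangular with respect to the number of crossings.

**(H4)** Let $\kappa=-l<0$, and let $F$ be monic of degree $l$, with constant term prescribed by $t$ in case (Q). Then $\mathcal Heis_\kappa$ acts on modules over the algebras $A_n/(F(x_1))$. The objects $\uparrow,\downarrow$ act by the biadjoint induction and restriction functors.

By (H2) we may assume $\kappa\le0$.

### The additive structure

By (H1), the objects $U_{m,n}=\;\uparrow^m\downarrow^n$, ordered by $m+n$, form a chain. There are no nonzero morphisms between objects with different values of $m-n$.

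We claim that the natural map from $A_m\otimes A_n^{op}\otimes Z$ to the layer at $U_{m,n}$ is an isomorphism. Choose the basis elements in (H3) in the form
$$(\text{cup part})\circ y\circ(\text{cap part}).$$
Here $y\in\operatorname{End}(U_{a,b})$ comes from the standard basis of $A_a\otimes A_b^{op}$. In the outer parts, the through strands are undotted and do not cross each other. Call $a+b$ the *rank* of this element.

Any morphism factoring through $U_{a,b}$ is a combination of basis elements of rank at most $a+b$. To see this, consider a composite of two basis elements through $U_{a,b}$ and use induction on $a+b$. If either has smaller rank, the composite factors through a smaller object. Otherwise their middle parts are adjacent and multiply inside $A_a\otimes A_b^{op}$.

So the ideal defining the layer is spanned over $Z$ by the basis elements of rank less than $m+n$. This proves the claim, and it also provides a section.

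For an idempotent $\varepsilon\in H_n$ and $V=H_n\varepsilon$, let $V^+=(\uparrow^n,\varepsilon)$, and let $V^-$ be its dual. Lemma 1(b) and Theorem C now give:
$$K_0(\mathcal Heis_\kappa)\text{ is free with basis }[V^+][W^-],\tag{9}$$
where $V,W$ run over the indecomposable projective modules of all the $H_n$.

### The multiplication

Give $\bigoplus_nK_0(H_n)$ the induction product, the restriction coproduct and the form $\dim\operatorname{Hom}$. It is standard that
$$[V]\longmapsto\sum_\lambda\dim\operatorname{Hom}(V,S^\lambda)\,s_\lambda$$
is an isometric Hopf isomorphism onto $\mathrm{Sym}^{(e)}$, where $S^\lambda$ is the Specht module. In case (D) this is Brauer theory. In case (Q), see [LLT, Ar] for characteristic zero; the image depends only on $e$ because the adjustment matrix is unitriangular [Ma, Chapter 6].

Thus $V\mapsto V^\pm$ defines two ring homomorphisms $\mathrm{Sym}^{(e)}\to K_0(\mathcal Heis_\kappa)$, written $f\mapsto f^\pm$. By (9), it remains only to prove relation (1) in $\mathbb Q\otimes K_0$.

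If $\kappa=0$, the undotted diagrams form a braided subcategory, namely the oriented Brauer or HOMFLY-PT skein category. Hence $V^+\otimes W^-\cong W^-\otimes V^+$, as required.

Now let $\kappa=-l<0$. After extending the field, choose $F$ in (H4) with roots in $l$ distinct $\sigma$-orbits. Parabolic induction from the $l$ level one quotients then gives the standard equivalence
$$\bigoplus_{n_1+\dots+n_l=n}(H_{n_1}\otimes\dots\otimes H_{n_l})\text{-mod}\;\simeq\;A_n/(F(x_1))\text{-mod};$$
see [DM], or [BK, Ro] for both cases. Taking classes of projective modules, we obtain an action of $K_0(\mathcal Heis_\kappa)$ on $(\mathrm{Sym}^{(e)})^{\otimes l}$. The form on this lattice is positive definite, so a class in it is determined by composition factors.

For a projective $H_s$-module $V$, the object $V^-$ acts by the exact functor $\operatorname{Hom}_{H_s}(V,-)$, where $H_s$ occupies the last $s$ positions. Apply it to the Mackey filtration of an induced module restricted to $A_{n-s}\otimes A_s$. This shows that $f^-$ acts by $(\Delta f)^\perp$, where $\Delta$ is the $l$-fold coproduct. By adjunction, $f^+$ acts by multiplication by $\Delta f$. Therefore
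$$p_r^+\longmapsto\sum_{i=1}^lp_r^{(i)},\qquad p_r^-\longmapsto\sum_{i=1}^lr\,\frac{\partial}{\partial p_r^{(i)}}.$$

These operators satisfy (1). Their normally ordered monomials are linearly independent, so by (9) the action is faithful. Hence (1) holds in $\mathbb Q\otimes K_0$. ∎

## 7. Proof of Theorem A

Work over $\mathbb C$, and write $\uparrow,\downarrow$ for the generating objects of $\mathcal H_{tw}$. Let $\mathbb S_n$ be the Sergeev superalgebra and $\widehat{\mathbb S}_n$ its degenerate affine version. Both are isomorphic to their opposites. Tensor products in this section are super tensor products.

We use the following known facts.

**(T1)** We have $\downarrow\uparrow\;\cong\;\uparrow\downarrow\oplus\,\mathbb 1\oplus\mathbb 1\{1\}$. The category acts on supermodules over the $\mathbb S_n$ by induction and restriction [CS].

**(T2)** Crossings, hollow dots and solid dots give actions of $\widehat{\mathbb S}_n$ on $\uparrow^n$ and $\downarrow^n$. In the action (T1), solid dots become Jucys–Murphy elements [OR].

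**(T3)** The simple $\mathbb S_n$-supermodules $L(\lambda)$ are indexed, up to parity shift, by strict partitions. The module $L(\lambda)$ has type $\mathsf Q$ exactly when $\ell(\lambda)$ is odd. Induction and restriction add and remove boxes of shifted diagrams. A box of content $c$ gives the eigenvalue $c(c+1)$ of the squared Jucys–Murphy element. The map $[L(\lambda)]\mapsto2^{-\lfloor\ell(\lambda)/2\rfloor}Q_\lambda$ is multiplicative for induction products and isometric for $\dim\operatorname{Hom}$ [WW].

**(T4)** There is an isomorphism $Z=\operatorname{End}(\mathbb 1)\cong\mathbb C[p_1,p_3,\dots]$ under which $p_r$ acts on $L(\lambda)$ by $\sum_i\lambda_i^r$. This is the main theorem of [KOR].

Put $U_{m,n}=\;\uparrow^m\downarrow^n$. Let $I\subset\operatorname{End}(U_{m,n})$ be the ideal spanned by morphisms factoring through the $U_{m-j,n-j}$ with $j>0$.

**Lemma 9.** *The natural map $B=\widehat{\mathbb S}_m\otimes\widehat{\mathbb S}_n\otimes Z\to\operatorname{End}(U_{m,n})/I$ is an isomorphism.*

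*Proof.* Surjectivity is the usual straightening of diagrams [Kh, OR]. Use induction on the number of crossings, not counting solid dots as crossings. Modulo diagrams with fewer crossings, the relations allow triple point moves, remove double crossings, and slide dots up to sign. Curls are zero or solid dots, and bubbles can be moved to the right edge. Thus reduced dotted diagrams span over $Z$. A matching containing a cup has a representative in $I$, and the other matchings have representatives in the image of $B$.

For injectivity, denote the solid dots on the upward and downward strands by $x_i$ and $y_j$. The algebra $B$ is finite and free over the central domain
$$C=\mathbb C[x_1^2,\dots,x_m^2]^{S_m}\otimes\mathbb C[y_1^2,\dots,y_n^2]^{S_n}\otimes Z.$$

Filter $B$ by polynomial degree. Then $\operatorname{gr}B$ is a crossed product of $\mathbb C[x,y]\otimes Z$ by $(\mathbb Z/2)^{m+n}\rtimes(S_m\times S_n)$, acting faithfully by signed permutations. Inverting the nonzero invariants gives a Galois crossed product, which is simple. So $\operatorname{gr}B$ is prime, and hence so is $B$. Therefore $B\otimes_C\operatorname{Frac}C$ is simple, and every nonzero ideal of $B$ meets $C\setminus\{0\}$. It suffices to prove that $C$ injects.

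Let $0\ne c\in C$, and choose $s$ such that the only generators of $Z$ occurring in $c$ are among $p_1,p_3,\dots,p_{2s-1}$. Take a strict partition $\lambda$ with $m+n+s$ parts, all at least $3$ and differing pairwise by at least $3$. Form $\nu$ by removing a box from each of the first $n$ rows and adding a box to each of the next $m$ rows.

By the branching rule, $L(\nu)$ occurs in $U_{m,n}L(\lambda)$ but not in $U_{m-j,n-j}L(\lambda)$ for $j>0$. So $I$ annihilates the $L(\nu)$-isotypic component of $U_{m,n}L(\lambda)$. By (T2)–(T4), $c$ acts on this component by its value at
$$y_j^2=\lambda_j(\lambda_j-1),\qquad x_i^2=\lambda_{n+i}(\lambda_{n+i}+1),\qquad p_r=\sum_i\lambda_i^r.$$

These $m+n+s$ polynomials in the parts of $\lambda$ are algebraically independent. Indeed, their Jacobian matrix is block triangular, with a nonsingular diagonal block and a Vandermonde block. The allowed $\lambda$ are Zariski dense, so $c$ acts by a nonzero scalar for some $\lambda$. Hence its image is not in $I$. ∎

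By (T1), the objects $U_{m,n}\oplus U_{m,n}\{1\}$ form a chain in the category of even morphisms. By Lemma 9, its layers are the algebras $B\rtimes\mathbb Z/2$, where $\mathbb Z/2$ acts by parity, and they have sections. Modules over $B\rtimes\mathbb Z/2$ are $B$-supermodules.

We now use Quillen's theorem [Qu, §6, Theorem 7] in the following form. If a nonnegatively filtered ring $R$ has $F_0R$ semisimple and $\operatorname{gr}R$ Noetherian of finite global dimension, then $K_0(F_0R)\cong K_0(R)$.

This applies to $B\rtimes\mathbb Z/2$ with $Z$ replaced by $\mathbb C[p_1,p_3,\dots,p_{2s-1}]$. The associated graded ring is a crossed product of a polynomial ring by a finite group in characteristic zero, so it satisfies the hypotheses. Passing to the colimit over $s$ and applying Lemma 1(b), we find that $K_0(\mathcal H_{tw})$ is free on the simple supermodules of the algebras $\mathbb S_m\otimes\mathbb S_n$, taken up to parity shift.

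These simple supermodules are indexed by pairs $(\lambda,\mu)$ of strict partitions. The outer product $L(\lambda)\boxtimes L(\mu)$ is simple unless both factors have type $\mathsf Q$. In that case it is the sum of a simple supermodule and its parity shift.

Finally, let $K_0(\mathcal H_{tw})$ act on $\Gamma$ through (T1) and (T3). The summand of $\uparrow^m$ corresponding to $L(\lambda)$ acts by the induction product with $L(\lambda)$, that is, by $2^{-\lfloor\ell(\lambda)/2\rfloor}Q_\lambda$. The summand of $\downarrow^n$ corresponding to $L(\mu)$ acts by the adjoint operator $2^{-\lfloor\ell(\mu)/2\rfloor}Q_\mu^\perp$. There is an extra factor $\frac12$ when both lengths are odd, so the basis element indexed by $(\lambda,\mu)$ acts by
$$2^{-\lfloor(\ell(\lambda)+\ell(\mu))/2\rfloor}Q_\lambda Q_\mu^\perp.$$
These operators form a $\mathbb Q$-basis of $\mathfrak h_{tw}$. The action is therefore faithful and has the stated image. ∎
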